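\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Jj}{\mathcal J}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Ww}{\mathcal W}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}

\title[Effective vanishing and plurigenera]{Effective vanishing and invariance of plurigenera\\ in positive and mixed characteristic}
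\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ in any characteristic. We prove that $\omega_X^n\otimes L^{n^2}\otimes N$ has no higher cohomology whenever $L$ is very ample and $N$ is nef. Hence the $m$-th plurigenus is constant, for $m\ge n^2+n$, in smooth families of $n$-folds with very ample canonical bundle. In equal characteristic $p$ the order $n^2$ is optimal. Over the Witt vectors, the plurigenera can jump for all $m$ up to order $n^{3/2}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fujita's vanishing theorem \cite{Fu} says that an ample line bundle $L$ on a projective variety $X$ has a power $L^m$ such that $L^m\otimes N$ has no higher cohomology for any nef line bundle $N$. For smooth $X$ in characteristic zero, Kodaira's theorem makes this effective. In characteristic $p$, where Kodaira's theorem is false \cite{Ra}, Fujita's proof gives no explicit $m$. Effective statements are available for surfaces \cite{Ek,DF} and for varieties of dimension at most $p$ that lift modulo $p^2$ \cite{DI}. We prove one with no condition on the dimension $n$, on $p$, or on liftings. If $X$ is smooth and $L$ is very ample, then Theorem~\ref{thm-fujita} gives
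\[
H^i\bigl(X,\omega_X^n\otimes L^{n^2}\otimes N\bigr)=0\qquad\text{for all $i>0$ and all nef $N$.}
\]
Bounds depending only on $n$ were known for global generation and very ampleness of adjoint bundles, by work of Smith \cite{Sm} and Keeler \cite{Ke}. We know of no earlier bound of this kind for the vanishing of all higher cohomology when $n\ge3$.

Our application is to the invariance of the plurigenera $P_m=h^0(\omega^m)$. For smooth projective families of general type in characteristic zero, invariance is a theorem of Siu \cite{Si}. In positive and mixed characteristic, plurigenera can jump for elliptic surfaces \cite{KU,Br} and for threefolds of general type \cite{Ko}. If the canonical bundle is ample, only finitely many can jump in a given family, and the problem is to say how far the jumps can go. For surfaces, $P_1$ can jump by Suh \cite{Su}, while $P_m$ is constant for $m\ge3$ by Ekedahl \cite{Ek}.

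We treat this problem in every dimension for very ample canonical bundles. By Theorem~\ref{thm-constant}, $P_m$ is constant for $m\ge n^2+n$. By Theorem~\ref{thm-jump}, there is an $\varepsilon=\varepsilon(p)>0$ such that, for all large $n$, all $P_m$ with $1\le m\le\varepsilon n^2$ can jump in a single family of characteristic $p$. So the threshold has order exactly $n^2$ in equal characteristic. In mixed characteristic we obtain jumps for $1\le m\le\varepsilon n^{3/2}$, even over the Witt vectors. This excludes a linear bound there too, but we do not determine the exact order. The examples are covers of projective bundles over Grassmannians. They are related to the homogeneous counterexamples to Kodaira vanishing of Lauritzen and Rao \cite{LR} and of Totaro \cite{To}.

\section{A result of Cartier}\label{sec-cartier}

Let $X$ be a smooth connected projective variety of dimension $n\ge1$ over an algebraically closed field. We write $\Omega^a$ for the sheaf of $a$-forms, $\omega_X$ for $\Omega^n$, and $H^j(\Ff)$ for $H^j(X,\Ff)$. Cohomology groups and sheaves of forms of negative degree are zero.

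In this section the characteristic is $p>0$. Let $F\colon X\to X$ be the absolute Frobenius, and let $B^a\subset Z^a\subset F_*\Omega^a$ be the $\Oo_X$-submodules of locally exact and of closed forms. Cartier's theorem, see \cite[Theorem~7.2]{Ka}, is the following.

\begin{thm}\label{thm-cartier}
For every $a\ge0$, there is an isomorphism of $\Oo_X$-modules $Z^a/B^a\cong\Omega^a$.
\end{thm}

In particular $Z^0\cong\Oo_X$, and there are exact sequences
\begin{gather}
0\longrightarrow Z^a\longrightarrow F_*\Omega^a\longrightarrow B^{a+1}\longrightarrow0,\label{eq-Z}\\
0\longrightarrow B^a\longrightarrow Z^a\longrightarrow\Omega^a\longrightarrow0.\label{eq-B}
\end{gather}
They give a well-known criterion for the injectivity of Frobenius; compare \cite{Ta} for $j=1$ and \cite{Hara} in general.

\begin{lem}\label{lem-frob}
Let $N$ be a line bundle on $X$, and let $j\ge1$. Suppose that
\[
H^i(\Omega^a\otimes N^{-1})=H^i(\Omega^a\otimes N^{-p})=0
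\]
for all $i<j$ and all $a$. Then $H^j(N^{-1})$ injects into $H^j(N^{-p})$.
\end{lem}

\begin{proof}
We have $F_*\Omega^a\otimes N^{-1}\cong F_*(\Omega^a\otimes N^{-p})$. We show by descending induction that $H^{j-a}(B^a\otimes N^{-1})=0$ for $1\le a\le j+1$. This is trivial for $a=j+1$. If it holds for $a+1$, with $a\ge1$, then \eqref{eq-Z} gives $H^{j-a}(Z^a\otimes N^{-1})=0$. Since also $H^{j-a-1}(\Omega^a\otimes N^{-1})=0$, it holds for $a$ by \eqref{eq-B}. So $H^{j-1}(B^1\otimes N^{-1})=0$, and the lemma follows from \eqref{eq-Z} with $a=0$.
\end{proof}

\section{Adjoint bundles and cohomology}\label{sec-vanishing}

We keep the notation of Section~\ref{sec-cartier}, but the characteristic is now arbitrary. To use Lemma~\ref{lem-frob} in an induction on $j$, we must pass from the cohomology of line bundles to that of twisted forms, at a cost that does not depend on $X$.

\begin{dfn}
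Let $A$ be a line bundle. A vector bundle $\Ff$ is \emph{$A$-split} if for every point $x\in X$ there is a section $s\in H^0(A)$ with $s(x)\ne0$ such that multiplication by $s$ factors through a trivial bundle,
\[
\Ff\xrightarrow{\ \alpha\ }\Oo_X^{\oplus b}\xrightarrow{\ \beta\ }\Ff\otimes A.
\]
\end{dfn}

\begin{lem}\label{lem-wedge}
Let $\Jj$ be a globally generated vector bundle of rank $r$, and put $A=\det\Jj$. Then $\wedge^a\Jj\otimes A^{-1}$ is $A$-split for $0\le a\le r$.
\end{lem}

\begin{proof}
Choose $g\colon\Oo_X^{\oplus r}\to\Jj$ that is an isomorphism at $x$. Put $s=\det g$ and $\beta=\wedge^ag$. Let
\[
\alpha\colon\wedge^a\Jj\otimes A^{-1}=(\wedge^{r-a}\Jj)^\vee\longrightarrow(\wedge^{r-a}\Oo_X^{\oplus r})^\vee=\wedge^a\Oo_X^{\oplus r}
\]
be the transpose of $\wedge^{r-a}g$. Then $\beta\alpha=s$ by the Laplace expansion of the determinant.
\end{proof}

The next argument transfers a homotopy along a resolution, as in the theory of matrix factorizations \cite{Ei}.

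\begin{lem}\label{lem-step}
If $\Ff$ is $A$-split, there is an exact sequence
\[
0\longrightarrow\Ff\longrightarrow\Tt\longrightarrow\Ff_1\otimes A\longrightarrow0
\]
in which $\Tt$ is a trivial bundle and $\Ff_1$ is an $A$-split vector bundle.
\end{lem}

\begin{proof}
Choose finitely many factorizations $s_\nu=\beta_\nu\alpha_\nu$ such that the $s_\nu$ have no common zero. Let $\Tt$ be the direct sum of the trivial bundles that occur, put $\alpha=(\alpha_\nu)_\nu\colon\Ff\to\Tt$, and extend each $\beta_\nu$ by zero to $\Tt$. Then $\beta_\nu\alpha=s_\nu$, so $\alpha$ is locally a split injection. Write its cokernel as $\tau\colon\Tt\to\Ff_1\otimes A$, with $\Ff_1$ a vector bundle.

The map $s_\nu-(\alpha\otimes1)\beta_\nu\colon\Tt\to\Tt\otimes A$ vanishes on the image of $\alpha$. It therefore equals $(\gamma_\nu\otimes1)\tau$ for some $\gamma_\nu\colon\Ff_1\to\Tt$. Composing with $\tau\otimes1$ gives $(\tau\gamma_\nu\otimes1)\tau=s_\nu\tau$. Since $\tau$ is surjective, $\tau\gamma_\nu$ is multiplication by $s_\nu$. So $\Ff_1$ is $A$-split.
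\end{proof}

\begin{thm}\label{thm-vanishing}
Let $L$ be a very ample line bundle on $X$, and put $A=\omega_X\otimes L^{n+1}$. For every ample line bundle $M$, every $0\le j<n$, and every $a$, we have
\begin{gather}
H^j(A^{-j}\otimes M^{-1})=0,\tag{$\mathrm V_j$}\\
H^j(\Omega^a\otimes A^{-j-1}\otimes M^{-1})=0.\tag{$\mathrm W_j$}
\end{gather}
\end{thm}

\begin{proof}
Let $\Jj$ be the bundle of first-order jets of $L$, an extension
\[
0\longrightarrow\Omega^1\otimes L\longrightarrow\Jj\longrightarrow L\longrightarrow0.
\]
It is globally generated because $L$ is very ample, and $\det\Jj=A$. So $A$ is globally generated, and its tensor product with an ample line bundle is ample. Below, $(\mathrm V_j)$ and $(\mathrm W_j)$ stand for the statements for all ample $M$ and all $a$.

We first show that $(\mathrm V_0),\dots,(\mathrm V_j)$ imply
\begin{equation}\label{eq-split}
H^j(\Ff\otimes A^{-j}\otimes M^{-1})=0\qquad\text{for $\Ff$ $A$-split and $M$ ample.}
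\end{equation}
By Lemma~\ref{lem-step}, this group is the middle term of an exact sequence
\[
H^{j-1}(\Ff_1\otimes A^{-(j-1)}\otimes M^{-1})\to H^j(\Ff\otimes A^{-j}\otimes M^{-1})\to H^j(\Tt\otimes A^{-j}\otimes M^{-1}).
\]
The first term vanishes by induction on $j$, and the last by $(\mathrm V_j)$.

Next we show that $(\mathrm V_0),\dots,(\mathrm V_j)$ imply $(\mathrm W_j)$, again by induction on $j$. For $0\le a\le n$, tensor the exact sequence
\[
0\longrightarrow\Omega^a\longrightarrow\wedge^a\Jj\otimes L^{-a}\longrightarrow\Omega^{a-1}\longrightarrow0
\]
with $A^{-j-1}\otimes M^{-1}$. The right-hand term has no $H^{j-1}$, by $(\mathrm W_{j-1})$ for the ample bundle $A\otimes M$ (or trivially, if $j=0$). The middle term becomes
\[
(\wedge^a\Jj\otimes A^{-1})\otimes A^{-j}\otimes(L^a\otimes M)^{-1}.
\]
It has no $H^j$, by Lemma~\ref{lem-wedge} and \eqref{eq-split}. This gives $(\mathrm W_j)$.

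It remains to prove $(\mathrm V_j)$ for $j<n$. In characteristic zero this is Kodaira's theorem, so let the characteristic be $p>0$. The statement $(\mathrm V_0)$ is clear. Let $1\le j<n$, and assume $(\mathrm V_i)$, and hence $(\mathrm W_i)$, for all $i<j$. Put $N=A^j\otimes M$. For $t\ge1$ and $0\le i<j$, the bundle $N^t\otimes A^{-i-1}$ is ample, so $(\mathrm W_i)$ gives
\[
H^i(\Omega^a\otimes N^{-t})=0.
\]
Applying Lemma~\ref{lem-frob} to $N,N^p,N^{p^2},\dots$, we find that $H^j(N^{-1})$ injects into $H^j(N^{-p^e})$ for every $e$. As $N$ is ample and $j<n$, the latter group is zero for large $e$, by Serre duality and Serre vanishing.
\end{proof}

\begin{thm}\label{thm-fujita}
Let $X$ be a smooth projective scheme of pure dimension $n\ge1$ over a field. If $L$ is very ample and $N$ is nef, then
\[
H^i\bigl(X,\omega_X^n\otimes L^{n^2}\otimes N\bigr)=0\qquad\text{for all $i>0$.}
\]
In particular, if $\omega_X^{-1}$ is nef, then $H^i(X,L^m)=0$ for all $i>0$ and $m\ge n^2$.
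\end{thm}

\begin{proof}
We may assume that the field is algebraically closed, that $X$ is connected, and that $i\le n$. Then
\[
\omega_X^n\otimes L^{n^2}\otimes N=\omega_X\otimes A^{n-i}\otimes M,\qquad M=A^{i-1}\otimes L\otimes N,
\]
and $M$ is ample. The first assertion follows from $(\mathrm V_{n-i})$ by Serre duality. For the second, take $N=\omega_X^{-n}\otimes L^{m-n^2}$.
\end{proof}

\section{Bundles on Grassmannians}\label{sec-grass}

From now on, $R$ is a discrete valuation ring with uniformizer $\pi$, fraction field $K$, and residue field $k$ of characteristic $p>0$. Subscripts denote base change.

\subsection{Binary forms}
Put $G=\SL_2$, let $V=Rx\oplus Ry$ be its standard representation, and put $S^d=\Sym^dV$. Representations are finite free modules, and equivariance is meant in the sense of group schemes.

For a representation $T$ over $R$, the submodule $T^G$ is saturated and spans $T_K^G$. Therefore
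\begin{equation}\label{eq-semi}
\dim_kT_k^G\ge\dim_KT_K^G,
\end{equation}
with equality if and only if every invariant of $T_k$ lifts to an invariant of $T$.

\begin{ntn}
Fix a power $q\ge p$ of $p$, and put
\[
u=(p-1)q-1,\qquad v=(p+1)q-1.
\]
Over a ring in which $p=0$, let $S^{a,q}\subset S^{aq}$ be the subrepresentation of forms of degree $a$ in $x^q$ and $y^q$.
\end{ntn}

Over such a ring, multiplication of forms is bijective on monomial bases and gives an isomorphism
\begin{equation}\label{eq-steinberg}
S^{q-1}\otimes S^{a,q}\cong S^{q-1+aq}.
\end{equation}
This is the simplest case of an identity of Andersen \cite{An} and Haboush \cite{Hab}.

\begin{lem}\label{lem-forms}
The representations $V$, $S^{q-1}$, and $S^u$ are self-dual over $R$, and $\Hom_G(S^u_K,S^v_K)=0$.
\end{lem}

\begin{proof}
The invariant $(x\otimes y-y\otimes x)^d\in S^d\otimes S^d$ defines a map $(S^d)^\vee\to S^d$. Its matrix is antidiagonal, with entries $\pm\binom di$. For $d=1$, $q-1$, or $u$, these are prime to $p$ by Lucas' theorem.

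It follows that $\Hom_G(S^u_K,S^v_K)$ is the space of equivariant polynomial maps $f\colon V_K\to S^v_K$ that are homogeneous of degree $u$. The form $f(x)$ is invariant under all substitutions $y\mapsto y+tx$, so it is a multiple of $x^v$. It also has weight $u\ne v$ for the diagonal torus, so it is zero. The orbit of $x$ is dense, and hence $f=0$.
\end{proof}

\begin{lem}\label{lem-retract}
For $a,b\ge0$, put
\[
T_{a,b}=S^u\otimes(S^{q-1})^{\otimes2a}\otimes V^{\otimes2b}.
\]
There is an equivariant map $\iota\colon S^u\to T_{a,b}$ over $R$ whose reduction $\iota_k$ has an equivariant left inverse.
\end{lem}

\begin{proof}
Let $C$ be $S^{q-1}$ or $V$. Tensoring with the identity element of $C^\vee\otimes C$ gives a map
\[
\iota_C\colon S^u\longrightarrow S^u\otimes C^\vee\otimes C\cong S^u\otimes C^{\otimes2}.
\]
By iteration, it suffices to show that $\iota_C$ has a left inverse over $k$. If $C_k$ is a tensor factor of $S^u_k$, we get one by contracting that factor with $C_k^\vee$. By \eqref{eq-steinberg}, this applies to $C=S^{q-1}$. It also applies to $C=V$ when $p=2$, since $u$ is then odd and $S^u_k\cong V_k\otimes S_k^{(u-1)/2,2}$. For $C=V$ and $p$ odd, use half the trace on $V^\vee\otimes V$.
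\end{proof}

\subsection{Two lattices}
By a \emph{polynomial representation of degree $e$} we mean a finite free module $W$ with a homomorphism $\rho$ from the monoid scheme of $2\times2$ matrices to $\End(W)$, whose entries are forms of degree $e$. If $W$ is one over $R$, then so is the inverse image in $W$ of a subrepresentation of $W_k$.

\begin{dfn}
Let $E\subset S^v$ be the inverse image of the subrepresentation $x^{pq}S^{q-1}_k+y^{pq}S^{q-1}_k$ of $S^v_k$. If $pR=0$, let $E'\subset S^{p,q}$ be the inverse image of $kx^{pq}+ky^{pq}$.
\end{dfn}

So $E$ is polynomial of degree $v$ and rank $(p+1)q$, and $E_K=S^v_K$. When $pR=0$, the representation $E'$ is polynomial of degree $pq$ and rank $p+1$, and \eqref{eq-steinberg} gives
\begin{equation}\label{eq-EE}
E\cong S^{q-1}\otimes E'.
\end{equation}

\begin{lem}\label{lem-socle}
There is a $G$-equivariant injection $S^u_k\to E_k$.
\end{lem}

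\begin{proof}
In characteristic $p$ we have
\[
d(x^iy^{p-i})=i\,x^{i-1}y^{p-i-1}(y\,dx-x\,dy)\qquad(0<i<p),
\]
and the form $y\,dx-x\,dy$ is $G$-invariant. So differentiation gives an equivariant surjection $S^p_k\to S^{p-2}_k$ with kernel $kx^p+ky^p$; it is one of the homomorphisms of Carter and Payne \cite{CP}. Replace $x,y$ by $x^q,y^q$ and tensor with $S^{q-1}_k$. By \eqref{eq-steinberg}, we get a surjection $S^v_k\to S^u_k$ whose kernel is the image of $E$. Thus $S^u_k\cong S^v/E$, and multiplication by $\pi$ identifies this with the subrepresentation $\pi S^v/\pi E$ of $E_k$.
\end{proof}

\subsection{Global sections}
Let $\ell\ge3$, and let $\Gr$ be the Grassmannian of rank $2$ quotients of $R^\ell$. It is the quotient by $\GL_2$ of the scheme $U$ of $2\times\ell$ matrices of rank $2$. It has relative dimension $2(\ell-2)$ and canonical bundle $\Oo(-\ell)$. A polynomial representation $(W,\rho)$ defines a vector bundle $\Ww$ on $\Gr$, whose sections are the maps $f\colon U\to W$ with $f(gz)=\rho(g)f(z)$. The determinant gives $\Oo(1)$.

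\begin{lem}\label{lem-sections}
Let $W$ be polynomial of degree $e$. Then $\Ww$ is globally generated, and $\det\Ww=\Oo(\tfrac12e\rk W)$. For $\kappa=k$ or $K$, and $m\ge0$, we have
\begin{equation}\label{eq-sections}
H^0(\Gr_\kappa,\Ww(m))\cong\bigoplus_{d_1+\dots+d_\ell=e+2m}\bigl(S^{d_1}\otimes\dots\otimes S^{d_\ell}\otimes W\bigr)_\kappa^G.
\end{equation}
\end{lem}

\begin{proof}
For a pair $I$ of columns, let $z_I$ be the corresponding $2\times2$ submatrix of $z$. The sections $z\mapsto\rho(z_I)w$, with $w\in W$, generate $\Ww$ where $z_I$ is invertible, and these open sets cover $\Gr$. The character $\det\rho$ has degree $e\rk W$, which gives $\det\Ww$.

The complement of $U_\kappa$ in $V_\kappa^{\oplus\ell}$ has codimension $\ell-1\ge2$. So the sections of $\Ww(m)$ over $\Gr_\kappa$ are the $G$-equivariant polynomial maps $V_\kappa^{\oplus\ell}\to W_\kappa$ that are homogeneous of degree $e+2m$. Decomposing by the degrees in the $\ell$ columns and using $V^\vee\cong V$, we get \eqref{eq-sections}.
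\end{proof}

\section{Finding sections that do not lift}\label{sec-jump}

Say that a vector bundle on a smooth projective $R$-scheme \emph{jumps} if its $h^0$ is larger on the special fibre than on the generic fibre. By semicontinuity, a bundle jumps as soon as one of its direct summands does. Let $\Ee$ and $\Ee'$ be the bundles on $\Gr$ defined by $E$ and $E'$.

\begin{lem}\label{lem-nolift}
For all $a,b\ge0$, the inequality \eqref{eq-semi} is strict for $T=T_{a,b}\otimes E$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem-forms}, $T_{a,b}$ is self-dual, so the invariants of $T$ are the equivariant maps $T_{a,b}\to E$. Let
\[
\varphi\colon(T_{a,b})_k\longrightarrow S^u_k\longrightarrow E_k
\]
be the left inverse from Lemma~\ref{lem-retract} followed by the injection from Lemma~\ref{lem-socle}. Then $\varphi\iota_k\ne0$. If $\varphi$ lifted to an equivariant map $\Phi$ over $R$, then $\Phi\iota\colon S^u\to E$ would be non-zero. Since $E_K=S^v_K$, this contradicts Lemma~\ref{lem-forms}.
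\end{proof}

\begin{prop}\label{prop-grass}
If $0\le m\le\tfrac14q(\ell-2q-2)$, then $\Ee(m)$ jumps. If moreover $pR=0$, then $\Ee'(m)$ jumps.
\end{prop}

\begin{proof}
Write $m+q=a(q-1)+b$ with $a\ge0$ and $0\le b\le q-2$. Since $q\ge2$, we have $a\le2m/q+2$, and so
\begin{equation}\label{eq-columns}
2a+2b+2\le4m/q+2q+2\le\ell.
\end{equation}
The representation $T_{a,b}$ is a tensor product of $2a+2b+1$ spaces of binary forms, of total degree
\[
u+2a(q-1)+2b=v+2m.
\]
Taking the remaining $d_i$ to be zero, we see that $(T_{a,b}\otimes E)^G_\kappa$ is one of the summands in \eqref{eq-sections}. Its dimension is larger for $\kappa=k$ than for $\kappa=K$ by Lemma~\ref{lem-nolift}, and the other summands satisfy \eqref{eq-semi}. So $\Ee(m)$ jumps.

For $\Ee'$, write instead $m+1=a(q-1)+b$ with $0\le b\le q-2$; then \eqref{eq-columns} still holds. Now $T_{a,b}\otimes S^{q-1}$ has $2a+2b+2$ factors, of total degree $pq+2m$. By \eqref{eq-EE}, the corresponding summand in \eqref{eq-sections} is again $(T_{a,b}\otimes E)^G_\kappa$.
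\end{proof}

\begin{prop}\label{prop-fano}
Put $r=(p+2)q-1$. Let $c=\binom{(p+1)q}{2}$; if $pR=0$, we may instead take $c=\binom{p+1}{2}q$. There is a smooth projective $R$-scheme $X$, with geometrically connected fibres of dimension $2c+3r-5$, and a very ample line bundle $L$ on $X$, such that $\omega_{X/R}\cong L^{-r}$ and $L^m$ jumps for all $1\le m\le qc/4$.
\end{prop}

\begin{proof}
Take $\ell=c+r$. Let $\Ww$ be $\Ee$ for the first choice of $c$ and $\Ee'$ for the second. By Lemma~\ref{lem-sections}, $\Ww$ is globally generated with determinant $\Oo(c)$. Its rank is at most $(p+1)q<r$. Put
\[
\Ff=\Ww\oplus\Oo^{\oplus(r-\rk\Ww)},
\]
and let $h\colon X=\PP(\Ff)\to\Gr$ be the bundle of rank one quotients. The fibres of $X$ over $R$ have dimension $2(\ell-2)+r-1=2c+3r-5$.

Since $\Ff$ is globally generated, $X$ embeds in the product of $\Gr$ and a projective space, and $L=\Oo_X(1)\otimes h^*\Oo(1)$ is very ample. We have
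\[
\omega_{X/R}\cong\Oo_X(-r)\otimes h^*\Oo(c-\ell)=L^{-r}.
\]
Because $\Ff$ has a trivial summand, $\Ww(m)$ is a direct summand of $h_*L^m=(\Sym^m\Ff)(m)$ for every $m\ge1$. Finally, $r\ge4q-1\ge2q+2$, so that $\ell-2q-2\ge c$, and Proposition~\ref{prop-grass} applies.
\end{proof}

\section{The plurigenera of canonically embedded varieties}

By a \emph{family of $n$-folds} we mean a smooth projective $R$-scheme $Y$ with geometrically connected fibres of dimension $n\ge1$.

\begin{thm}\label{thm-constant}
Let $Y$ be a family of $n$-folds, and suppose that $\omega_{Y_k}^t$ is very ample for some $t\ge1$. Then $P_m(Y_k)=P_m(Y_K)$ for all $m\ge tn^2+n$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm-fujita} on $Y_k$, with $L=\omega^t$ and $N=\omega^{m-tn^2-n}$. The bundle $\omega^m$ has no higher cohomology on $Y_k$, and by semicontinuity it has none on $Y_K$. The Euler characteristic is the same on the two fibres.
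\end{proof}

\begin{thm}\label{thm-jump}
For every prime $p$ there are $\varepsilon>0$ and $n_0$ with the following property. Let $R$ be a discrete valuation ring with infinite residue field of characteristic $p$, and let $n\ge n_0$. Then there is a family of $n$-folds $Y$ over $R$, with $\omega_{Y/R}$ very ample, such that
\[
P_m(Y_k)>P_m(Y_K)\qquad\text{for all}\quad
1\le m\le
\begin{cases}
\varepsilon n^2&\text{if $K$ has characteristic $p$},\\
\varepsilon n^{3/2}&\text{if $K$ has characteristic $0$}.
\end{cases}
\]
\end{thm}

\begin{proof}
Take $X$ and $L$ from Proposition~\ref{prop-fano}, with the second choice of $c$ if $pR=0$. Put $d=r+2=(p+2)q+1$, which is prime to $p$. Embed $X$ in a projective space by $L$. By Bertini's theorem, there is a form of degree $d$ over $k$ that cuts out a smooth divisor on $X_k$. Lift its coefficients to $R$, obtaining $\sigma\in H^0(X,L^d)$, and let $f\colon Y\to X$ be the cyclic cover $\zeta^d=\sigma$ in the total space of $L$.

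The scheme $Y$ is projective and flat over $R$ with smooth special fibre, so it is smooth. We have
\[
f_*\Oo_Y=\bigoplus_{j=0}^{d-1}L^{-j},\qquad\omega_{Y/R}\cong f^*(\omega_{X/R}\otimes L^{d-1})\cong f^*L.
\]
The first formula shows that the fibres are geometrically connected. The sections of $L$ together with $\zeta$ embed the total space of $L$ as the projective cone over $X$ minus its vertex, so $\omega_{Y/R}$ is very ample. Since $L^m$ is a direct summand of $f_*\omega_{Y/R}^m$, we get $P_m(Y_k)>P_m(Y_K)$ for all $1\le m\le qc/4$.

Taking the product with a smooth plane quartic over $R$ raises the dimension by one. It keeps the canonical bundle very ample, and it multiplies $P_m$ by the same positive integer on both fibres. So we get the same jumps in every dimension $n\ge2c+3r-5$.

Put $\delta=1$ if $pR=0$, and $\delta=2$ otherwise. Then $c\ge q^\delta$ and $2c+3r-5\le C_pq^\delta$, for a constant $C_p$ depending only on $p$. For $n\ge C_pp^2$, choose the largest power $q$ of $p$ with $C_pq^\delta\le n$. Then $q\ge p$ and $q>p^{-1}(n/C_p)^{1/\delta}$. Hence
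\[
qc/4\ge q^{\delta+1}/4\ge\varepsilon\,n^{1+1/\delta}
\]
for some $\varepsilon>0$ depending only on $p$.
\end{proof}

\begin{rmk}
A line bundle that jumps has non-zero $H^1$ on the special fibre. Take $R=\overline{\F}_p[[\pi]]$. The varieties $Y_k$ above, and the Fano varieties $X_k$ of Proposition~\ref{prop-fano}, then show that the exponent $n^2$ in Theorem~\ref{thm-fujita} has the optimal order in every characteristic $p$, in both assertions.
\end{rmk}

\begin{rmk}
If $k$ is finite, the form required in the proof exists over a finite extension of $k$. The construction therefore works over a discrete valuation ring $R'$ that is finite \'etale over $R$. The geometric fibres of the Weil restriction to $R$ are products of $[R':R]$ conjugates of the original ones. So over every $R$, for example $\Z_p$, and for every $m_0$, there is a family with very ample canonical bundle in which $P_1,\dots,P_{m_0}$ all jump.
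\end{rmk}

\begin{rmk}
Keeler \cite{Ke} proves that on a smooth projective $n$-fold, $\omega\otimes L^{n+2}$ is very ample if $L$ is ample and globally generated. So Theorem~\ref{thm-constant} applies with $t=n+3$ whenever $\omega_{Y_k}$ is ample and globally generated. If $\omega_{Y_k}$ is only assumed to be ample, we do not obtain a bound that depends on $n$ alone.
\end{rmk}

\begin{exa}
Let $p=2$. Over $W(\overline{\F}_2)$, the choice $q=16$ gives $r=63$ and $c=1128$, and so a family of dimension $2440$ in which $P_m$ jumps for all $1\le m\le4512$. Over $\overline{\F}_2[[\pi]]$, the choice $q=32$ gives $r=127$ and $c=96$, and so a family of dimension $568$ in which $P_m$ jumps for all $1\le m\le768$.
\end{exa}

\end{document}
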